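\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\title{Ergodic components of $p$-adic character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The mapping class group of a closed surface of genus $g\geq2$ acts on the characters of the surface group in $\SL_2(\Q_p)$. We show that for every $g$ and $p$ the action on the characters with dense image is not ergodic. A positive proportion of all characters lies in an open set with $3g-3$ independent invariant functions. Thus the $p$-adic analogue of Goldman's ergodicity conjecture fails, and Glasner's ergodicity theorem for free groups does not extend to surface groups. We also determine the local structure of almost every ergodic component. The Bruhat--Tits tree attaches a canonical multicurve to each character, and the component is locally a level set of the traces along this multicurve.
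\end{abstract}

\section{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq 2$ with fundamental group $\pi$. The mapping class group $\Mod(S)$ acts on the conjugacy classes of representations of $\pi$ in a semisimple group $G$ and preserves a symplectic volume. For compact Lie groups the action is ergodic on every connected component, by Goldman \cite{Go97} and Pickrell and Xia \cite{PX}. For $G=\PSL_2(\R)$ Goldman \cite{Go06} conjectured ergodicity on the components other than the two Teichm\"uller spaces. March\'e and Wolff \cite{MW} proved this in genus two for Euler class $\pm1$.

Over a $p$-adic field the corresponding problem for free groups was solved by Glasner \cite{Gl}: for $n\geq3$ the group $\mathrm{Aut}(F_n)$ acts ergodically on the representations $F_n\to\PSL_2(\Q_p)$ with dense image. For surface groups, orbit closures of $p$-adic integral characters have been studied by Salehi Golsefidy and Tamam \cite{ST}. These characters belong to representations with bounded image. This leaves the $p$-adic form of Goldman's question, which to our knowledge has not been answered for any closed surface: is the action on the representations with dense image ergodic, at least after fixing discrete invariants such as an Euler class?

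We will see in Section \ref{sct:integrable} that the answer is negative for all $g$ and $p$. There is an invariant open set of dense representations for which exactly $3g-3$ simple closed curves have integral trace. The symmetric functions of these traces are independent invariants, so no countable partition makes the action ergodic (Theorem \ref{thm:integrable}). In Section \ref{sct:volume} we prove that this set takes up a positive proportion of the volume.

In Section \ref{sct:components} we show that locally there are no other invariants. Let $C(\chi)$ be the set of simple closed curves which have integral trace at the character $\chi$ and cross no simple closed curve of integral trace. For almost every $\chi$, both the orbit closure and the ergodic component of $\chi$ agree near $\chi$ with the level set
\[
\{\chi' : \chi'(c)=\chi(c)\text{ for all }c\in C(\chi)\}
\]
(Theorem \ref{thm:components}). In particular the component has positive measure exactly if $C(\chi)$ is empty. We do not determine the number of components of positive measure, see Section \ref{sct:empty}.

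Both theorems rest on a result of Section \ref{sct:bounded}: the pants decompositions with integral traces form a non-empty connected subgraph of the pants graph. We prove it by comparing the splittings of $\pi$ which come from the action on the Bruhat--Tits tree, using the tracks of Dunwoody \cite{Du}. It is an analogue of the connectedness theorem of Bowditch \cite{Bo} for curves of small trace on the punctured torus. The approximation of twist flows by Dehn twists is taken from Goldman and Xia \cite{GX}. Related non-archimedean phenomena appear in the work of March\'e and Simon \cite{MS} on valuations attached to multicurves and in that of Jang \cite{Ja} on Markov surfaces.

\section{Characters and twists}\label{sct:characters}

Let $\X$ be the $\SL_2$-character variety of $\pi$ over $\Q$. It is geometrically irreducible of dimension $6g-6$ (\cite{RBC}), and its coordinate ring is generated by finitely many of the functions $x_\gamma=\tr\rho(\gamma)$. The characters of absolutely irreducible representations form a smooth open subvariety. Over it the representation variety is a principal $\PGL_2$-bundle, and it carries an algebraic symplectic form $\omega$ (\cite{Go84}).

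Let $X\subset\X(\Q_p)$ be the set of characters of absolutely irreducible representations $\rho:\pi\to\SL_2(\Q_p)$. This is an open subset and a $p$-adic manifold, and $\rho$ can locally be chosen to depend analytically on its character. The group $\Mod(S)$ acts on $X$ and preserves the measure $\mu=|\omega^{3g-3}|$. We call $\chi\in X$ \emph{generic} if it lies on no proper closed subvariety of $\X$ defined over $\Q$. Almost every character is generic. We call $\chi$ \emph{dense} if $\rho(\pi)$ is dense in $\SL_2(\Q_p)$.

A \emph{curve} is an isotopy class of essential simple closed curves on $S$. Two curves \emph{cross} if their geometric intersection number is positive. A \emph{multicurve} is a possibly empty set of pairwise non-crossing curves. The maximal multicurves have $3g-3$ elements and are called \emph{pants decompositions}.

Let $P$ be a pants decomposition and $c\in P$. Cutting $S$ along $P\setminus\{c\}$ leaves one piece $Y_c$ which is not a pair of pants. It is a one-holed torus or a four-holed sphere, and we set $e=1$ or $e=2$ accordingly. A curve $c'$ in $Y_c$ which meets $c$ exactly $e$ times is called \emph{dual} to $c$. The dual curves form $e$ orbits under the Dehn twist $T_c$. Replacing $c$ by $c'$ is an \emph{elementary move}. By Hatcher and Thurston (\cite{HT}, see also \cite{Ha}) any two pants decompositions of a compact orientable surface, possibly with boundary, are joined by elementary moves.

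If $Z\in\SL_2$ commutes with $\rho(c)$, we can cut the flat bundle of $\rho$ along $c$ and reglue it with $Z$. This is the \emph{twist} of $\rho$ by $Z$. It does not change the trace of a curve which does not cross $c$. For $Z=\rho(c)^n$ it gives the action of $T_c^{n}$, with a suitable sign convention. By Goldman \cite{Go86} we can normalize $\omega$ so that the Hamiltonian vector field $\xi_c$ of $x_c$ is the derivative at $s=0$ of the twist by
\[
\exp\bigl(s(\rho(c)-\rho(c)^{-1})\bigr).
\]
This is an algebraic identity, so it holds over $\Q_p$ as well as over $\C$.

\begin{lem}\label{lem:trace}
Let $c'$ be dual to $c\in P$. Suppose that $\rho(c)=\diag(\lambda,\lambda^{-1})$ with $\lambda\neq\pm1$ in some basis over an extension of $\Q_p$.
\begin{enumerate}[i)]
\item After the twist by $\diag(t,t^{-1})$ the trace of $c'$ is $A_+t^e+A_0+A_-t^{-e}$, where the coefficients are polynomials in the matrix entries of $\rho$.
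\item If $\rho$ is absolutely irreducible on the pairs of pants adjacent to $c$, then $A_+A_-\neq0$.
\item The quantities $\alpha=A_0$ and $\beta=4A_+A_-$ are rational functions over $\Q$ of the traces $x_d$ with $d\in P$, and
\begin{equation}\label{eq:bracket}
\xi_c(x_{c'})^2=e^2\,(x_c^2-4)\bigl((x_{c'}-\alpha)^2-\beta\bigr).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
Applying $T_c^{\pm1}$ to $c'$ only replaces $t$ by $\lambda t$ or $\lambda^{-1}t$. So it suffices to treat one dual curve in each orbit.

For a one-holed torus let $a=\rho(c)$ and $b=\rho(c')$. The twist multiplies $b$ by $\diag(t,t^{-1})$, hence $A_+=b_{11}$, $A_-=b_{22}$ and $A_0=0$. The group of the pair of pants is generated by $a$ and $bab^{-1}$, and these have a common eigenvector if $b_{11}b_{22}=0$. The trace of the boundary curve is $\tr[a,b]=2-b_{12}b_{21}(x_c^2-4)$. This expresses $b_{11}b_{22}=1+b_{12}b_{21}$ by traces of curves in $P$.

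For a four-holed sphere we can take $\rho(c')=uv$, where $u$ and $v$ are the images of boundary loops of $Y_c$ on opposite sides of $c$. The twist conjugates $v$, hence
\[
A_+=u_{21}v_{12},\qquad A_-=u_{12}v_{21},\qquad A_0=u_{11}v_{11}+u_{22}v_{22}.
\]
The groups of the two pairs of pants are $\langle\rho(c),u\rangle$ and $\langle\rho(c),v\rangle$, which gives ii). For a suitable sign, $\tr u$ and $\tr(\rho(c)^{\pm1}u)$ are traces of curves in $P$. Therefore $u_{11}$ and $u_{22}$ are rational functions of these traces and $\lambda$, and they are exchanged by $\lambda\mapsto\lambda^{-1}$. The same holds for $v$. Since $u_{12}u_{21}=u_{11}u_{22}-1$, and likewise for $v$, the functions $\alpha$ and $\beta$ are rational in the traces.

In both cases $\xi_c(x_{c'})=e(\lambda-\lambda^{-1})(A_+-A_-)$. Squaring gives \eqref{eq:bracket}.
\end{proof}

\begin{ex}\label{ex:basic}
Let $\lambda=1+p^2$ and $x=\lambda+\lambda^{-1}$, and set
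\[
a=\begin{pmatrix}\lambda&1\\0&\lambda^{-1}\end{pmatrix},\qquad
b=\begin{pmatrix}\lambda&0\\x-\lambda^2-\lambda^{-2}&\lambda^{-1}\end{pmatrix}.
\]
The matrices $a$, $b$ and $ab$ have trace $x$, and $\tr[a,b]-2=-(x-2)^2(x+1)\neq0$. So they define an absolutely irreducible representation of the group of a pair of pants. All elements of $\SL_2(\Q_p)$ with trace $x$ are conjugate in $\SL_2(\Q_p)$, because their centralizers in $\GL_2(\Q_p)$ contain elements of every determinant. Hence we can glue copies of this representation along any pants decomposition $P$. We get a representation $\rho_P$ of $\pi$ with the following properties:
\begin{itemize}
\item $\rho_P$ is absolutely irreducible on every pair of pants.
\item For $c\in P$ the eigenvalues of $\rho_P(c)$ are units of $\Z_p$ of infinite order.
\end{itemize}
Both properties are preserved by twists along $P$ and by small perturbations.
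\end{ex}

\begin{cor}\label{cor:generic}
Let $\chi$ be generic and $P$ a pants decomposition. Then $\xi_c(x_{c'})\neq0$ at $\chi$ whenever $c'$ is dual to $c\in P$. The differentials $dx_c$ with $c\in P$ are linearly independent at $\chi$, and the values $x_c(\chi)$ are distinct and transcendental.
\end{cor}
\begin{proof}
By Lemma \ref{lem:trace} the algebraic function $\xi_c(x_{c'})$ is non-zero at some twist of $\rho_P$, hence at $\chi$. If we choose one dual curve for each element of $P$, the matrix $(\xi_c(x_{d'}))_{c,d\in P}$ is diagonal and invertible. So the $\xi_c$, and with them the $dx_c$, are independent. The functions $x_c$ are therefore algebraically independent over $\Q$, and so are their values at a generic point.
\end{proof}

\begin{lem}\label{lem:dense}
Let $G\subset\SL_2(\Q_p)$ be an unbounded subgroup. Suppose that $G$ contains two elements $a,b$ of infinite order and integral trace which generate an absolutely irreducible group. Then $G$ is dense.
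\end{lem}
\begin{proof}
The Zariski closure of $\langle a,b\rangle$ is $\SL_2$ or the normalizer of a torus. In the second case $a$ and $b$ would lie in the torus, as they have infinite order. So $G$ is Zariski dense. Its closure $\overline G$ contains the infinite compact group $\overline{\langle a\rangle}$ and thus has a non-zero Lie algebra. This Lie algebra is invariant under $G$, hence equal to $\mathfrak{sl}_2(\Q_p)$, and $\overline G$ is open. By a theorem of Tits every proper open subgroup of $\SL_2(\Q_p)$ is bounded (\cite{Pr}).
\end{proof}

\section{Bounded pants decompositions}\label{sct:bounded}

Let $\T$ be the Bruhat--Tits tree of $\SL_2(\Q_p)$, for which we refer to \cite{Se}. Its vertices are divided into even and odd ones, and the group preserves both classes. A subgroup is bounded if and only if it fixes a vertex. An element fixes a vertex if and only if its trace lies in $\Z_p$. Otherwise it has a translation length $\ell>0$, and its trace has absolute value $p^{\ell/2}$.

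In this section we fix a representation $\rho$ with character $\chi\in X$. It need not be generic.

\begin{defn}
A curve $c$ is \emph{bounded} if $x_c(\chi)\in\Z_p$. A pants decomposition is \emph{bounded} if all its curves are. A multicurve $D$ is a \emph{splitting} if the fundamental group of every component of $S\setminus D$ has bounded image.
\end{defn}

Thus a splitting writes $\pi$ as a graph of groups with cyclic edge groups whose vertex groups fix vertices of $\T$. Every pants decomposition which contains a splitting is bounded.

To construct splittings, fix a simplicial triangulation of $S$ and lift it to the universal cover $\tilde S$. A \emph{labelling} is a $\rho$-equivariant map $f$ from the vertices of $\tilde S$ to the vertices of $\T$. Since $\pi$ acts freely, we can choose its values arbitrarily on representatives of the finitely many orbits.

Extend $f$ equivariantly to $F:\tilde S\to\T$ by mapping each edge linearly onto a segment and collapsing each triangle onto the tripod spanned by the images of its corners. In a triangle, the preimage of an interior point of a leg is an arc joining two different sides. So the preimage of the set of all midpoints of edges of $\T$ descends to a closed $1$-manifold $\Lambda(f)\subset S$ in normal position. It meets the edge with lift $uv$ in $d(f(u),f(v))$ points. Recall that a $1$-manifold in normal position is determined up to isotopy by these numbers. Let $D(f)$ be the multicurve formed by the essential components of $\Lambda(f)$.

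\begin{lem}\label{lem:splitting}
$D(f)$ is a splitting. If $M$ is a multicurve of bounded curves, realized by disjoint circles in the $1$-skeleton, then $f$ can be chosen so that $D(f)\cup M$ is a multicurve.
\end{lem}
\begin{proof}
A component of the preimage of $S\setminus\Lambda(f)$ is mapped by $F$ into the open ball of radius $\frac12$ around a vertex. Its stabilizer fixes this vertex. Deleting the contractible components of $\Lambda(f)$ only fills discs into the remaining pieces, and deleting parallel copies only adds annuli to them. So the pieces of $S\setminus D(f)$ have bounded image.

The stabilizer of a lift of a curve in $M$ fixes a vertex of $\T$. Hence we can choose $f$ constant on every such lift. Then $\Lambda(f)$ is disjoint from $M$.
\end{proof}

\begin{lem}\label{lem:step}
Suppose that two labellings $f$ and $f'$ differ only on the orbit of one vertex $u$, and that $f(u)$ and $f'(u)$ are adjacent. Then $D(f)\cup D(f')$ is a multicurve.
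\end{lem}
\begin{proof}
We may assume that $f(u)$ is even and $f'(u)$ is odd. Let $h$ be the equivariant map which sends $u$ to the midpoint between them and agrees with $f$ on the other orbits. Extend it to $H:\tilde S\to\T$ as above.

Let $Q_0$ and $Q_1$ be the sets of points at distance $\frac14$ from an even and from an odd vertex, respectively. These sets are invariant and disjoint, and they contain no centre or endpoint of one of our tripods. So $H^{-1}(Q_0)$ and $H^{-1}(Q_1)$ descend to disjoint $1$-manifolds in normal position.

Every edge of $\T$ contains one point of each set. For any vertex $w$ of $\T$ the segment from $h(u)$ to $w$ contains $d(f(u),w)$ points of $Q_1$ and $d(f'(u),w)$ points of $Q_0$. Thus the two $1$-manifolds meet each edge of the triangulation as often as $\Lambda(f')$ and $\Lambda(f)$ do, and are isotopic to them.
\end{proof}

\begin{thm}\label{thm:connected}
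Bounded pants decompositions exist, and every bounded curve is contained in one. Any two of them are joined by a sequence of elementary moves through bounded pants decompositions.
\end{thm}
\begin{proof}
Apply Lemma \ref{lem:splitting} with $M$ empty or a single bounded curve, and extend $D(f)\cup M$ to a pants decomposition. This proves the first statement.

Let $P$ and $P'$ be bounded pants decompositions. Choose a triangulation whose $1$-skeleton contains both. As they are maximal multicurves, Lemma \ref{lem:splitting} gives labellings $f$ and $f'$ with $D(f)\subset P$ and $D(f')\subset P'$. Since $\T$ is connected, there is a sequence $f=f_0,\dots,f_n=f'$ in which consecutive labellings are related as in Lemma \ref{lem:step}. For $1\leq j\leq n$ choose a pants decomposition
\[
P_j\supset D(f_{j-1})\cup D(f_j),
\]
and set $P_0=P$ and $P_{n+1}=P'$. Then $P_j$ and $P_{j+1}$ both contain $D(f_j)$. We apply the theorem of Hatcher and Thurston to the components of $S\setminus D(f_j)$. It joins $P_j$ to $P_{j+1}$ through pants decompositions containing the splitting $D(f_j)$, and all of these are bounded.
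\end{proof}

\begin{defn}
The \emph{canonical multicurve} $C(\chi)$ is the set of bounded curves which cross no bounded curve. We write $X_k=\{\chi\in X:|C(\chi)|=k\}$ for $0\leq k\leq 3g-3$.
\end{defn}

We have $C(\varphi\chi)=\varphi C(\chi)$ for $\varphi\in\Mod(S)$, so the sets $X_k$ are invariant.

\begin{cor}\label{cor:semicontinuous}
$C(\chi)$ is the intersection of all bounded pants decompositions. For all $\chi'$ near $\chi$ we have $C(\chi')\subset C(\chi)$.
\end{cor}
\begin{proof}
A curve in $C(\chi)$ belongs to every bounded pants decomposition, by maximality. The converse holds because every bounded curve lies in one. The intersection is already attained by finitely many pants decompositions, and these remain bounded near $\chi$ because $\Z_p$ is open.
\end{proof}

\section{Integrable characters}\label{sct:integrable}

We call a character \emph{integrable} if it lies in $X_{3g-3}$, that is, if its bounded curves are exactly the curves of one pants decomposition. This is a condition on all curves of $S$. Theorem \ref{thm:connected} reduces it to the dual curves, whose traces we know.

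\begin{thm}\label{thm:integrable}
For every $g\geq2$ and every prime $p$ there is a non-empty $\Mod(S)$-invariant open set $W\subset X$ of dense integrable characters. The coefficients of the polynomial
\[
\prod_{c\in C(\chi)}\bigl(z-x_c(\chi)\bigr)
\]
define an invariant analytic map $W\to\Q_p^{3g-3}$ which is a submersion almost everywhere. In particular $\Mod(S)$ does not act ergodically on any invariant set which meets $W$ in positive measure.
\end{thm}
\begin{proof}
Fix a pants decomposition $P$ and start with the representation $\rho_P$ of Example \ref{ex:basic}. For each $c\in P$ choose representatives of the $T_c$-orbits of dual curves. Their coefficients $A_+$ are non-zero by Lemma \ref{lem:trace}.

Now twist along every $c\in P$ by $\diag(p^{-N},p^{N})$, taken in an eigenbasis of $\rho_P(c)$. The twist along $c$ does not change the conjugacy class of the restriction to $Y_d$ for $d\neq c$. So for large $N$ the coefficients of the new representation satisfy
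\begin{equation}\label{eq:dominant}
|A_+|>\max\{1,|A_0|,|A_-|\}
\end{equation}
for all the finitely many chosen curves. These inequalities and the two properties in Example \ref{ex:basic} persist on a compact open neighbourhood $U\subset X$ of its character.

Let $\chi\in U$. Every curve dual to $c$ has trace $A_+\lambda^{en}+A_0+A_-\lambda^{-en}$ for some $n\in\Z$ and one of the chosen representatives. Since $|\lambda|=1$, this trace has absolute value $|A_+|>1$ by \eqref{eq:dominant}. Thus $P$ is bounded, but no elementary move leads from $P$ to a bounded pants decomposition. By Theorem \ref{thm:connected} the bounded curves are exactly those of $P$. Moreover $\chi$ is dense by Lemma \ref{lem:dense}.

Set $W=\Mod(S)\cdot U$. On $\varphi U$ we have $C(\chi)=\varphi P$, so the polynomial is analytic in $\chi$. It is invariant by construction. Its coefficients have independent differentials at generic points by Corollary \ref{cor:generic}. Hence their level sets have measure zero, whereas an invariant map is almost everywhere constant on an ergodic set.
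\end{proof}

\section{Ergodic components}\label{sct:components}

We now turn to arbitrary generic characters. The first step is to find enough bounded curves.

\begin{prop}\label{prop:rank}
Let $\chi\in X_k$ be generic and $m=6g-6-k$. There are $m$ bounded curves whose Hamiltonian vector fields at $\chi$ form a basis of the common kernel of the $dx_c$ with $c\in C(\chi)$.
\end{prop}
\begin{proof}
Let $P$ be a bounded pants decomposition. By Corollary \ref{cor:semicontinuous} each curve of $P\setminus C(\chi)$ is missing from some bounded pants decomposition. By Theorem \ref{thm:connected} there is therefore a sequence of elementary moves, starting at $P$ and passing through bounded pants decompositions, in which each of these curves is removed at least once.

Number these curves $c_1,\dots,c_r$ in the order of their first removal, where $r=3g-3-k$. Let $c_j'$ be the curve which replaces $c_j$ at that moment. For $l>j$ the curve $c_l$ is still present then, so it does not cross $c_j'$. With Corollary \ref{cor:generic} we get at $\chi$
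\[
\xi_{c_l}(x_{c_j'})=0\quad\text{for }l>j,\qquad \xi_{c_j}(x_{c'_j})\neq0 .
\]
Consider a relation $\sum_{c\in P}a_c\,dx_c+\sum_j b_j\,dx_{c_j'}=0$ at $\chi$. Evaluating it on $\xi_{c_r},\dots,\xi_{c_1}$ in turn gives $b_r=\dots=b_1=0$. Then all $a_c$ vanish by Corollary \ref{cor:generic}.

So the $3g-3+r=m$ bounded curves in $P\cup\{c_1',\dots,c_r'\}$ have independent Hamiltonian vector fields. None of them crosses $C(\chi)$. Hence these fields lie in the common kernel, which has dimension $m$.
\end{proof}

\begin{thm}\label{thm:components}
Let $\chi\in X_k$ be generic and let $\tau=(x_c)_{c\in C(\chi)}:X\to\Q_p^k$. There is a compact open neighbourhood $V$ of $\chi$, on which $\tau$ is a submersion, with the following properties:
\begin{enumerate}[i)]
\item A subgroup $H\subset\Mod(S)$ generated by powers of Dehn twists preserves every fibre of $\tau|_V$ and acts on it minimally and uniquely ergodically.
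\item $V\cap X_k$ is a union of fibres of $\tau|_V$.
\item Two points of $V\cap X_k$ in the same $\Mod(S)$-orbit lie in the same fibre.
\end{enumerate}
In particular the closure of the orbit of $\chi$ meets $V$ exactly in the fibre through $\chi$, a submanifold of codimension $k$.
\end{thm}
\begin{proof}
Let $d_1,\dots,d_m$ be the curves of Proposition \ref{prop:rank}. We proceed in three steps.

Step 1: Powers of the Dehn twists lie on analytic flows.
Choose representations $\rho_z$ depending analytically on the character $z$ near $\chi$. Each $\rho_\chi(d_i)$ lies in a profinite group. So there is $n\geq1$ such that all $\rho_z(d_i)^n$ are close to the identity for $z$ near $\chi$. For $t\in\Z_p$ let $\Phi_i(t,z)$ be the character of the twist of $\rho_z$ along $d_i$ by
\[
\exp\bigl(t\log(\rho_z(d_i)^n)\bigr).
\]
This is analytic in $(t,z)$, and for $t\in\Z$ it equals $T_{d_i}^{nt}z$. The trace of $\rho_\chi(d_i)$ is transcendental. Hence $\log(\rho_\chi(d_i)^n)$ is a non-zero multiple of $\rho_\chi(d_i)-\rho_\chi(d_i)^{-1}$, and $\partial_t\Phi_i(0,\chi)$ is a non-zero multiple of $\xi_{d_i}$.

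Step 2: Proof of i).
By Proposition \ref{prop:rank} we can choose analytic coordinates $z\in\Q_p^m\times\Q_p^k$ centred at $\chi$, whose last $k$ components are $\tau-\tau(\chi)$, such that $\partial_t\Phi_i(0,0)$ is the standard basis vector $e_i$. We use the maximum norm. We have
\[
\Phi_i(t,z)=z+t\,\eta_i(t,z),\qquad \eta_i(0,0)=e_i,
\]
with $\eta_i$ analytic. The last $k$ components of $\eta_i$ vanish, since $d_i$ does not cross $C(\chi)$. Choose $s$ so large that for $|t|,|z|,|z'|\leq p^{-s}$
\[
|\eta_i(t,z)-e_i|\leq p^{-1},\qquad
|t|\,|\eta_i(t,z)-\eta_i(t,z')|\leq p^{-1}|z-z'| .
\]
Let $V$ be the ball $|z|\leq p^{-s}$ and let $H$ be generated by the $T_{d_i}^{np^s}$. By these estimates $H$ acts on $V$ by isometries and preserves the fibres.

Let $z\neq z'$ lie in the same fibre, at distance $\delta$. Choose $t_i\in p^s\Z$ with $|t_i-(z_i'-z_i)|\leq\delta/p$. Applying $\Phi_1(t_1,\cdot),\dots,\Phi_m(t_m,\cdot)$ to $z$ gives a point of $Hz$ at distance at most $\delta/p$ from $z'$. By iteration $Hz$ is dense in the fibre. The closure of $H$ in the isometry group of the fibre is therefore a compact group acting transitively. So there is a unique invariant probability measure. It is the Haar measure in our coordinates, because isometries permute the balls of each radius.

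Step 3: Proof of ii) and iii).
By Corollaries \ref{cor:semicontinuous} and \ref{cor:generic} we can increase $s$ so that $C(z)\subset C(\chi)$ for all $z\in V$, and so that the sets $x_c(V)$ with $c\in C(\chi)$ are pairwise disjoint. Then $V\cap X_k$ is the subset of $V$ where $|C(z)|\geq k$. It is closed by Corollary \ref{cor:semicontinuous} and invariant under $H$, so ii) follows from i).

If $z$ and $\varphi z$ lie in $V\cap X_k$, then $C(z)=C(\varphi z)=C(\chi)$. Thus $\varphi$ permutes $C(\chi)$. Since $x_{\varphi c}(\varphi z)=x_c(z)$ and the sets $x_c(V)$ are disjoint, the permutation is trivial. Hence $\tau(\varphi z)=\tau(z)$.
\end{proof}

\begin{cor}\label{cor:decomposition}
In the situation of Theorem \ref{thm:components}, a measurable function on $V\cap X_k$ agrees almost everywhere with a $\Mod(S)$-invariant measurable function on $X$ if and only if it agrees almost everywhere with a Borel function of $\tau$.

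Up to a null set, $X_0$ is a countable disjoint union of invariant open sets on which $\Mod(S)$ acts ergodically. For $k\geq1$ the set $X_k$ contains no ergodic set of positive measure.
\end{cor}
\begin{proof}
On $V$ the measure $\mu$ is equivalent to Haar measure. By i) and Fubini's theorem an invariant function is almost everywhere a function of $\tau$. Conversely, by iii) a Borel function of $\tau$ on $V\cap X_k$ extends invariantly to the countably many translates of this set, and we extend it by zero elsewhere.

Countably many of the sets $V$ cover the generic points of $X_k$. For $k=0$ the open set $\Mod(S)\cdot V$ is ergodic. Two such sets which meet agree up to a null set, and we merge them. For $k\geq1$ the fibres of $\tau|_V$ have measure zero, which gives the last statement.
\end{proof}

\section{The proportion of integrable characters}\label{sct:volume}

The space $X$ has infinite measure, so we compare volumes in an exhaustion. Fix $\gamma_1,\dots,\gamma_q\in\pi$ whose traces generate the coordinate ring of $\X$, and for $L\geq1$ set
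\[
B_L=\{\chi\in X:|x_{\gamma_j}(\chi)|\leq p^L\text{ for all }j\}.
\]
The implied constants in this section do not depend on $L$.

\begin{prop}\label{prop:upper}
We have $\mu(B_L)=O(L^{6g-6})$.
\end{prop}
\begin{proof}
Let $n=3g-3$. Fix a pants decomposition $P$ and a dual curve $c'$ for each $c\in P$, and write $y_c=x_{c'}$. The Poisson brackets of the $x_c$ among each other vanish, and the matrix $(\xi_c(y_d))$ is diagonal. Hence outside a proper subvariety the map $(x,y)$ is \'etale and
\[
\frac{\omega^n}{n!}=\pm\prod_{c\in P}\frac{dx_c\wedge dy_c}{\xi_c(y_c)} .
\]
There its fibres have bounded cardinality. On $B_L$ all $|x_c|$ and $|y_c|$ are at most some $R=p^{O(L)}$. By \eqref{eq:bracket} it thus suffices to bound
\[
\int_{|x|,|y|\leq R}\ \prod_{c\in P}|x_c^2-4|^{-1/2}\,\bigl|(y_c-\alpha_c(x))^2-\beta_c(x)\bigr|^{-1/2}\,dy\,dx .
\]
The rational functions $\beta_c$ are non-zero by Lemma \ref{lem:trace} and Example \ref{ex:basic}.

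For $\beta\in\Q_p^\times$ consider the integral of $|u^2-\beta|^{-1/2}$ over a ball of radius $R$. The region $|u|\leq|\beta|^{1/2}$ contributes $O(1)$: its integral is finite and, by scaling, depends only on the square class of $\beta$. Each sphere $|u|=p^j>|\beta|^{1/2}$ contributes less than $1$. The ball lies either in one sphere or in $\{|u|\leq R\}$. So the integral is $O(L+|\log|\beta||)$, and we are left with
\[
\int_{|x|\leq R}\ \prod_{c\in P}\bigl(L+\bigl|\log|\beta_c(x)|\bigr|\bigr)\,|x_c^2-4|^{-1/2}\,dx .
\]

Divide the range of each $x_c$ into $\Z_p$ and the spheres $|x_c|=p^{j}$ with $j\geq1$. This gives $O(L^n)$ boxes. In each box rescale the variables by powers of $p$ to variables $z_c\in\Z_p$. The measure $|x_c^2-4|^{-1/2}dx_c$ becomes $|z_c^2-4|^{-1/2}dz_c$ on $\Z_p$, or $dz_c$ on $\Z_p^\times$. Both densities lie in $L^{3/2}$.

The numerator and the denominator of $\beta_c$ each take the form $p^lF(z)$, where $|l|=O(L)$ and $F$ is a polynomial of bounded degree whose largest coefficient has absolute value $1$. For such $F$ the set $\{z\in\Z_p^n:|F(z)|\leq\delta\}$ has measure $O(\delta^\varepsilon)$, uniformly in $F$, for some $\varepsilon>0$. This standard estimate follows from Lagrange interpolation in one variable and then from Fubini's theorem by induction. Consequently $\log|\beta_c|$ has norm $O(L)$ in $L^{3n}(\Z_p^n)$. By H\"older's inequality each box contributes $O(L^n)$.
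\end{proof}

\begin{thm}
The set $W$ of Theorem \ref{thm:integrable} satisfies
\[
\liminf_{L\to\infty}\frac{\mu(W\cap B_L)}{\mu(B_L)}>0 .
\]
\end{thm}
\begin{proof}
Let $P$ and $U$ be as in the proof of Theorem \ref{thm:integrable}. For a character in $U$ the image of each pair of pants is generated by two elements which, like their product, fix vertices of $\T$. So it fixes a vertex (\cite{Se}, I.6.5). This gives an equivariant map from the Bass--Serre tree of $P$ to $\T$. Vertex stabilizers in $\SL_2(\Q_p)$ are open, so after shrinking $U$ these maps have a common Lipschitz constant.

The translation length of $\gamma\in\pi$ in the Bass--Serre tree is the intersection number $i(\gamma,P)$. Hence there is a constant $a$ such that for all $\gamma\in\pi$ and $\varphi\in\Mod(S)$
\[
|x_\gamma|\leq p^{\,a\, i(\gamma,\varphi P)}\qquad\text{on }\varphi U .
\]
Fix a hyperbolic metric on $S$. The numbers $i(\gamma_j,\varphi P)$ are at most a constant times the length of $\varphi P$. So there is $b>0$ such that $\varphi U\subset B_L$ whenever $\varphi P$ has length at most $bL$.

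By Mirzakhani (\cite{Mi}, Theorem 1.1) the number of such multicurves $\varphi P$ is asymptotic to a positive multiple of $L^{6g-6}$. Different multicurves give disjoint sets $\varphi U$, since $C(\chi)=\varphi P$ on $\varphi U$. All these sets have measure $\mu(U)>0$. The theorem now follows from Proposition \ref{prop:upper}.
\end{proof}

\section{When the multicurve is empty}\label{sct:empty}

Every character with bounded image lies in $X_0$. A generic character with unbounded image is dense. Indeed it has a bounded pants decomposition by Theorem \ref{thm:connected}, and Lemma \ref{lem:dense} applies to any of its pairs of pants. Dense characters occur in $X_0$ as well.

\begin{ex}
Let $a_1,b_1,\dots,a_g,b_g$ be standard generators of $\pi$. Choose two separating curves which fill $S$, for instance a separating curve and its image under a high power of a pseudo-Anosov map. Let $\rho(b_1)=\diag(p,p^{-1})$, let $\rho(b_2)$ be a matrix with non-zero off-diagonal entries, and send the other generators to the identity. This representation is unbounded and absolutely irreducible.

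Separating curves lie in the commutator subgroup of $\pi$. So both of our curves are bounded if $\rho(b_2)$ is close enough to the identity. Every curve crosses one of them. Hence a neighbourhood of the character of $\rho$ consists of unbounded characters in $X_0$. By Corollary \ref{cor:decomposition} there is an open ergodic component in which almost every character is dense.
\end{ex}

Thus for all $g$ and $p$ the dense characters contain both open ergodic components and an open set on which every ergodic component has measure zero. The canonical multicurve does not distinguish the open components from each other, and we do not know whether their number is finite.

\begin{thebibliography}{99}
\bibitem{Bo} B.~H.~Bowditch, Markoff triples and quasifuchsian groups, Proc. London Math. Soc. 77 (1998).
\bibitem{Du} M.~J.~Dunwoody, The accessibility of finitely presented groups, Invent. Math. 81 (1985).
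\bibitem{Gl} Y.~Glasner, A zero-one law for random subgroups of some totally disconnected groups, Transform. Groups 14 (2009).
\bibitem{Go84} W.~M.~Goldman, The symplectic nature of fundamental groups of surfaces, Adv. Math. 54 (1984).
\bibitem{Go86} W.~M.~Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, Invent. Math. 85 (1986).
\bibitem{Go97} W.~M.~Goldman, Ergodic theory on moduli spaces, Ann. of Math. 146 (1997).
\bibitem{Go06} W.~M.~Goldman, Mapping class group dynamics on surface group representations, in: Problems on mapping class groups and related topics, Proc. Sympos. Pure Math. 74, 2006.
\bibitem{GX} W.~M.~Goldman, E.~Z.~Xia, Ergodicity of mapping class group actions on $\mathrm{SU}(2)$-character varieties, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.
\bibitem{Ha} A.~Hatcher, Pants decompositions of surfaces, preprint, 1999.
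\bibitem{HT} A.~Hatcher, W.~Thurston, A presentation for the mapping class group of a closed orientable surface, Topology 19 (1980).
\bibitem{Ja} S.~Jang, Tropical dynamics of Markov surfaces, preprint, 2023.
\bibitem{MS} J.~March\'e, C.-L.~Simon, Automorphisms of character varieties, Ann. H. Lebesgue 4 (2021).
\bibitem{MW} J.~March\'e, M.~Wolff, The modular action on $\PSL_2(\R)$-characters in genus 2, Duke Math. J. 165 (2016).
\bibitem{Mi} M.~Mirzakhani, Growth of the number of simple closed geodesics on hyperbolic surfaces, Ann. of Math. 168 (2008).
\bibitem{PX} D.~Pickrell, E.~Z.~Xia, Ergodicity of mapping class group actions on representation varieties I. Closed surfaces, Comment. Math. Helv. 77 (2002).
\bibitem{Pr} G.~Prasad, Elementary proof of a theorem of Bruhat--Tits--Rousseau and of a theorem of Tits, Bull. Soc. Math. France 110 (1982).
\bibitem{RBC} A.~S.~Rapinchuk, V.~V.~Benyash-Krivetz, V.~I.~Chernousov, Representation varieties of the fundamental groups of compact orientable surfaces, Israel J. Math. 93 (1996).
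\bibitem{ST} A.~Salehi Golsefidy, N.~Tamam, Closure of orbits of the pure mapping class groups in the character variety, preprint, 2024.
\bibitem{Se} J.-P.~Serre, Trees, Springer, 1980.
\end{thebibliography}

\end{document}
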